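# Small tori generate: quantum cohomology from the Fukaya category of an arbitrary closed symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich conjectured that quantum cohomology is the Hochschild cohomology of the Fukaya category. We prove this for every closed symplectic manifold of dimension at least four, in the following form: Hochschild cohomology is taken over the Novikov ring, and the Novikov parameter is inverted afterwards. No hypothesis on the existence of Lagrangians is needed. The reason is a generation theorem. Up to arbitrarily small torsion and adic completion, finitely many standard tori in Darboux balls generate every unobstructed Lagrangian, and their products generate the diagonal.

## 1. Introduction

Let $\Lambda_0$ be the Novikov ring over $\mathbb R$, with parameter $T$ and maximal ideal $\Lambda_+$. Put $\Lambda=\Lambda_0[T^{-1}]$. Let $(X,\omega)$ be a closed connected symplectic manifold. A *collection* is a finite set $\mathbb L$ of pairwise transverse, closed, embedded, spin Lagrangians in $X$. It defines a $\mathbb Z/2$-graded $A_\infty$-category $\mathrm{Fuk}(X,\mathbb L)$ over $\Lambda_0$, whose objects are members of $\mathbb L$ with bounding cochains [FOOO1, Fu].

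### Previous results

Kontsevich [Ko] conjectured that $QH^*(X)$ is the Hochschild cohomology of the Fukaya category. The best general result is due to Abouzaid–Fukaya–Oh–Ohta–Ono [AFOOO], following [Ab, Ga] in the exact case. They prove the isomorphism, and split-generation over $\Lambda$, *assuming* a collection whose open–closed map hits the unit over $\Lambda$. This assumption is known in special families, such as toric manifolds [AFOOO] and Calabi–Yau manifolds for which part of mirror symmetry has been established [PS]. For general $X$ it is unknown whether the Fukaya category over $\Lambda$ has any nonzero object (see [HH]).

The category over $\Lambda_0$ contains more information.

- Kuwagaki–Petr–Shende [KPS] compute it from contact and sheaf data, for Lagrangians with Legendrian lifts to the prequantization bundle of a monotone manifold. They recover $QH^*(\mathbb{CP}^1)$ in this way.
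- Ambrosioni–Biran–Cornea [ABC] prove that finitely many objects generate up to arbitrarily small energy, for exact Lagrangians in cotangent disc bundles and for classes of curves on $S^2$ and $T^2$. Guillermou–Viterbo–Zhang [GVZ] also prove the cotangent case.
- Abouzaid–Groman–Varolgunes [AGV] prove descent for weakly involutive covers.

### The new result

**Theorem.** *Let $(X,\omega)$ be any closed connected symplectic manifold of dimension $2n\ge4$, and let $\delta>0$. There is a collection $\mathbb A$ of unobstructed Lagrangian tori, each a product of round circles in a Darboux ball of diameter less than $\delta$, with the following property.*

*Let $\mathbb L\supset\mathbb A$ be any collection and put $\mathcal F=\mathrm{Fuk}(X,\mathbb L)$. Then $\mathcal F$ has a full subcategory $\mathcal A$, with one object on each torus of $\mathbb A$, such that:*

**(A)** *There is an injective homomorphism of $\Lambda_0$-algebras $\kappa:QH^*(X;\Lambda_0)\to HH^*(\mathcal F)$ whose cokernel is killed by $T^\delta$. In particular*
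$$QH^*(X;\Lambda)\;\cong\;HH^*(\mathcal F)\otimes_{\Lambda_0}\Lambda .$$

**(B)** *For all objects $L,L'$ of $\mathcal F$, the kernel and cokernel of the Yoneda map*
$$HF(L,L')\longrightarrow H^*\mathrm{Hom}_{\mathcal A}\big(\mathcal F(L',-),\mathcal F(L,-)\big)$$
*are killed by $T^\delta$.*

**(C)** *For every object $L$, the class $T^\delta[1_L]$ is divisible by every power of $T$ in the cohomology of the quotient $\mathcal F/\mathcal A$. If a set of objects $\mathcal G$ split-generates $L$ over $\Lambda$, then $T^\delta[1_L]=0$ in $\mathcal F/(\mathcal A\cup\mathcal G)$.*

*The tori can be chosen transverse to any collection given in advance.*

There is no monotonicity, rationality, fillability or nondegeneracy assumption. Part (B) says that one finite set of tori computes the Floer cohomology of all objects, up to $T^\delta$. Part (C) turns any split-generation theorem over $\Lambda$ into generation over $\Lambda_0$ with arbitrarily small loss. This is an analogue, for general $X$, of the retract approximability of [ABC].

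If $[\omega]$ is rational, the circles can be given rational areas. The tori then lift to a Legendrian link in the prequantization bundle of a multiple of $\omega$. Thus Lagrangians of the kind studied in [KPS] suffice to recover quantum cohomology, and also the Floer theory of Lagrangians having no Legendrian lift.

**Scope.** The order of operations in (A) matters. The tori are displaceable, so $\mathcal A\otimes\Lambda$ is the zero category. The Hochschild complex is an infinite product and does not commute with inverting $T$. We do not prove the version of Kontsevich's conjecture in which $T$ is inverted first. The map $\kappa$ is the closed–open map in its quilted form, defined through the diagonal; we do not compare it with the version defined by interior marked points. We do not treat bulk deformations or weak bounding cochains.

### Outline

As in [AS, Ga], it suffices to generate the diagonal $\Delta\subset X^-\times X$ by product Lagrangians. We first work modulo a small power $T^\varepsilon$, where Floer theory is local, in the spirit of [Ch].

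In one Darboux chart, we place a product of two tori at each vertex of a triangulation of mesh about $h$. The simplicial chain complex then appears inside the bar complex. This resolves $\Delta$ over the chart with energy loss $O(h^2)$.

We do not glue these resolutions. Instead we multiply their error terms, and the product vanishes for support reasons, as in Lusternik–Schnirelmann theory. Since $\varepsilon$ does not depend on $h$, the total loss can be made smaller than $\varepsilon$. Nakayama's lemma then handles all higher energies.

## 2. Input from Floer theory

We use the de Rham model of [Fu, FOOO2]. The following list contains what we need from it. Item (F2), and the energy-zero formulas in (F3), are read off from the definition of the operations.

**(F1) The category** [Fu, Theorem 1.3 and §3]. Fix a compatible almost complex structure $J$. A finite transverse set of relatively spin Lagrangians defines a curved, strictly unital $A_\infty$-category, independent of choices up to homotopy equivalence. For $L\ne L'$, the module $CF(L,L')$ is free on $L\cap L'$. We have $CF(L,L)=\Omega(L)\widehat\otimes\Lambda_0$, with unit $1$.

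The operations are *gapped*: $\mathfrak m_k=\sum_E T^E\mathfrak m_{k,E}$, with $E$ in a discrete submonoid of $\mathbb R_{\ge0}$. For a single $L$, the energy-zero part is the de Rham algebra, and the exponents $E$ are sums of areas of holomorphic discs and spheres. The same restriction on exponents holds for the equivalences comparing different choices. Inserting bounding cochains gives an uncurved category.

Our sign convention is that the bar differential is
$$D(y_0|\cdots|y_r)=\sum_{i\le j}(-1)^{\sum_{l<i}(|y_l|+1)}\,y_0|\cdots|\mathfrak m(y_i,\dots,y_j)|\cdots|y_r .$$

**(F2) Low-energy operations** [Fu, §3; FOOO2]. Given $k_0$ and $E_0$, the choices can be made so that each $\mathfrak m_{k,E}$ with $k\le k_0$ and $E\le E_0$ is integration over an arbitrarily small perturbation of the compact moduli space of stable polygons of area $E$. Consequently:

- an open condition on the images of the marked points that holds on the moduli space also holds on the support of the operation;
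- the degree of the operation is determined by the virtual dimension;
- a moduli space that is a regular closed manifold contributes its usual class.

**(F3) The correspondence tri-module** [Fu, §§5–6]. Give $X^-\times X$ the almost complex structure $(-J)\oplus J$ and the background bundle $\mathrm{pr}_1^*TX$. Consider a transverse set consisting of $\Delta$ and some products $K=A\times B$, with $A,B\in\mathbb L$. For $Z$ in this set and $L,L'\in\mathbb L$, there is a gapped tri-module
$$\mathcal N_Z(L,L')=\Omega\big((L\times L')\cap Z\big)\widehat\otimes\Lambda_0 .$$
It is a left module in $L$ and $Z$ and a right module in $L'$. Its operations count quilted strips, weighted by area.

At energy zero only constant quilts contribute, and the unit of $\Delta$ acts by $\pm\mathrm{id}$. Let $u$ be the constant function $1$ in $\mathcal N_\Delta(L,L)$ or in $\mathcal N_K(A,B)$. Acting on $u$ gives maps
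$$CF(L',L)\to\mathcal N_\Delta(L',L),\qquad CF(L,L')\to\mathcal N_\Delta(L,L'),$$
$$CF(Z,K)\to\mathcal N_Z(A,B)\quad(Z=\Delta,K),\qquad CF(L,A)\widehat\otimes CF(B,L')\to\mathcal N_K(L,L').$$
The constant quilts defining these maps are regular. At energy zero and up to sign, the first three maps are the tautological identifications and the last induces the Künneth isomorphism.

**(F4) The diagonal** [FOOO3, Theorem 1.9]. The diagonal has a bounding cochain $b_\Delta$ for which $HF(\Delta,\Delta)\cong QH^*(X;\Lambda_0)$ as rings. That reference uses singular chains; we use the de Rham version of the same algebra.

We also use the monotonicity lemma [Si].

**(M)** Fix compact families of compatible almost complex structures and of closed embedded Lagrangians. There are $c,r_0>0$ with the following property. Suppose a connected stable curve passes through $y$ and leaves the ball $B(y,r)$, where $r\le r_0$. Suppose its boundary in that ball is empty or lies on a single Lagrangian of the family. Then its area is at least $cr^2$.

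## 3. Algebra over the Novikov ring

Right modules are covariant, like $\mathcal F(L,-)$. A $\Lambda_0$-module is *complete* if it is torsion-free and $T$-adically complete. Morphism complexes of modules, and Hochschild complexes, are the usual products of spaces of $\Lambda_0$-multilinear maps. They are complete whenever the target is. An *equivalence* of complexes means a chain homotopy equivalence over $\Lambda_0$.

We use four standard facts.

**(A1)** A gapped chain map that is a quasi-isomorphism at energy zero is an equivalence. Indeed, one perturbs a contraction of the energy-zero cone.

**(A2)** A morphism of modules or bimodules that is objectwise an equivalence is a homotopy equivalence. This follows from the length filtration.

**(A3) Yoneda.** Suppose a cycle $u\in P(L)$ induces a homotopy equivalence $\mathcal F(L,-)\to P$. If $M$ is homotopy equivalent to a strictly unital module, then evaluation at $u$ is an equivalence $\mathrm{Hom}(P,M)\to M(L)$. The usual homotopy, which inserts the unit, works over any ring. Applying this in each variable gives the corresponding statement for bimodules $\mathcal F(-,A)\widehat\otimes\mathcal F(B,-)$.

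**(A4) Cyclic elements** [Fu, §6]. Let $(P,\mathfrak n)$ be a gapped left or right module over a curved gapped algebra $C$. Let $u\in P$. Suppose that, at energy zero, $u$ is closed and $x\mapsto\mathfrak n_1(x;u)$ is an isomorphism $C\to P$. Then there is a unique odd $b\in\Lambda_+C$ with
$$\sum_k\mathfrak n_k(b,\dots,b;u)=0,$$
and $b$ is a bounding cochain. It is found by iteration, so $b\equiv0 \bmod T^a$ whenever $\mathfrak n_0(u)\equiv0\bmod T^a$.

Next recall the quotient construction [LO; GPS, §3.1]. Let $\mathcal K$ be a full subcategory of an uncurved, strictly unital category $\mathcal B$. For a right $\mathcal B$-module $M$, put
$$M_{\mathcal K}(Z)=M(Z)\oplus\bigoplus_{r\ge1,\;K_i\in\mathcal K}M(K_1)\otimes\mathcal B(K_1,K_2)\otimes\cdots\otimes\mathcal B(K_r,Z),$$
with the usual shifts and the bar differential $D$. These sums and tensor products are not completed.

If $M$ is contractible on the objects of $\mathcal K$, then $M(Z)\to M_{\mathcal K}(Z)$ is a quasi-isomorphism. If $M$ is strictly unital, then $M_{\mathcal K}$ is strictly unital and is contractible on $\mathcal K$; the contraction appends a unit.

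Taking $M=\mathcal B(Z,-)$ gives the unital $A_\infty$-algebra $Q(Z)=(\mathcal B/\mathcal K)(Z,Z)$, which acts on every $M_{\mathcal K}(Z)$. The product of two words $w,w'$ is a signed sum of terms. Each term concatenates the words and applies one $\mathfrak m$ to a nonempty final segment of $w$ followed by a nonempty initial segment of $w'$. In our applications $Q(Z)$ is torsion-free, since torsion-free $\Lambda_0$-modules are flat.

**Lemma 1.** *Suppose $T^\beta[1]\in T^\varepsilon H^*Q(Z)$ with $\beta<\varepsilon$. Let $M$ be a complete right $\mathcal B$-module that is contractible on $\mathcal K$, and assume $1_Z$ acts bijectively on $H=H^*M(Z)$. Then $T^\beta H=0$.*

*Proof.* The ring $H^*Q(Z)$ acts on $H\cong H^*M_{\mathcal K}(Z)$. Hence $T^\beta H\subset T^\eta(T^\beta H)$, where $\eta=\varepsilon-\beta>0$. Let $z_0$ be a cycle representing a class in $T^\beta H$. Inductively write $z_j=T^\eta z_{j+1}+dy_j$, where $z_{j+1}$ is a cycle with class in $T^\beta H$. By completeness, $z_0=d\big(\sum_jT^{j\eta}y_j\big)$. ∎

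## 4. Small tori are unobstructed

Fix $J$ on $X$. For each $x\in X$, choose a Darboux chart $B(R)\subset\mathbb C^n$ centred at $x$, with $J$ standard at the origin. Take $R$ so small that the chart has diameter less than $\delta$, and that Euclidean and Riemannian distances on it agree within a factor of $2$.

Let $S\subset\mathbb C^n$ be a product of $n$ round circles, each passing through $0$ and tangent there to $\mathbb R$, which enclose areas
$$(a,a,2a,\dots,2a).$$
This is where we use $n\ge2$.

**Lemma 2.** *For sufficiently small $a$, every torus $A=v+e^{i\varphi}S$ with $|v|\le R/6$ has a spin structure and a bounding cochain $b_A\equiv0\bmod T^a$. Every nonconstant stable disc on $A$ has area at least $a$.*

*Proof.* Assume $S\subset B(R/6)$. Choose a path $J_t$ from $J$ to a structure $J_1$ that is standard on $B(2R/3)$. By (M), there is $\hbar>0$, independent of $a$ and $t$, bounding below the area of nonconstant spheres and of stable discs on $A$ that leave $B(2R/3)$. Take $2a\le\hbar$. Discs inside the ball have area in $a\mathbb Z$. So all exponents along the path lie in $\{0,a\}\cup[2a,\infty)$.

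Transfer the $A_\infty$-structure to the translation-invariant forms $H=H^*(A;\mathbb R)$ [FOOO1, §5.4]. These form a subalgebra of $\Omega(A)$. Therefore the only energy-zero operation on $H$ is $\mathfrak m_{2,0}$, the signed exterior product.

For $J_1$, the discs of area $a$ fill the first or the second circle and are constant in the other coordinates. Call their classes $\beta_1,\beta_2$. They are regular, and the boundaries in each family cover $A$ once. As in [Cho], there are signs $s_1,s_2$ such that
$$\mathfrak m_{0,a}=(s_1+s_2)\,1,\qquad \mathfrak m_{1,a}(\xi)=\pm\big(s_1\xi(\partial\beta_1)+s_2\xi(\partial\beta_2)\big)\,1\quad(\xi\in H^1).$$
Changing the spin structure along the first circle reverses $s_1$ only. So we can arrange $\mathfrak m_{0,a}=0$. Since $a$ is the minimal area along the whole path, these formulas also hold for $J$.

Put $\partial=\mathfrak m_{1,a}$, and choose $\xi\in H^1$ with $\partial\xi=1$. The $A_\infty$ relation at order $T^a$ is the Leibniz rule for $\partial$. It gives
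$$\partial o=0\ \Longrightarrow\ o=\partial y,\quad\text{where }y=-\mathfrak m_{2,0}(\xi,o).\tag{1}$$
The same holds with coefficients in $\Lambda_0/T^a$.

Write $P(b)=\sum_k\mathfrak m_k(b,\dots,b)$. Suppose $b$ is odd, $b\equiv0\bmod T^a$, and $P(b)=T^Eo$ with $E\ge2a$ and $o\in H^{\rm even}\otimes\Lambda_0$. This holds initially for $b=0$. The $A_\infty$ relations give
$$\sum\mathfrak m(b,\dots,b,o,b,\dots,b)=0 .$$
The terms involving $\mathfrak m_{2,0}$ cancel, because $H$ is graded commutative. Hence $\partial o\equiv0\bmod T^a$.

By (1), choose an odd $y$ with $\partial y\equiv o\bmod T^a$, and put $b'=b-T^{E-a}y$. Odd elements square to zero, so $\mathfrak m_{2,0}$ contributes to neither $P(b)$ nor $P(b')$. Every remaining term of $P(b')-P(b)$, other than $-T^E\partial y$, is divisible by $T^{E+a}$. Thus $P(b')\equiv0\bmod T^{E+a}$.

The iteration converges to a bounding cochain divisible by $T^a$. Its transfer back to $\Omega(A)$ is also divisible by $T^a$. ∎

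## 5. The configuration of tori

Put $m=2n$ and identify $\Delta$ with $X$.

### 5.1 The local model

Work in the chart at $x$, with $a$ as in Lemma 2. Fix a strictly monotone sequence $\theta_0,\dots,\theta_m$ in $(-\pi/4,\pi/4)$. We call $j\in\{0,\dots,m\}$ a *colour*. For small $v\in\mathbb C^n$ put
$$A_{j,v}=v+e^{-i\theta_j}S,\qquad B_{j,v}=v+ie^{i\theta_j}S,\qquad K_{j,v}=A_{j,v}\times B_{j,v}\subset X^-\times X .$$

Rotating a circle about one of its points through an angle in $(0,\pi)$ gives a circle meeting it transversally in two points. So $A_{j,v}$ and $B_{j,v}$ meet transversally in $2^n$ points, one of which is $v$. Equivalently, $K_{j,v}$ meets $\Delta$ transversally in these points.

In the unitary coordinates $\zeta_\pm=(\bar z\mp iz')/\sqrt2$ on $\overline{\mathbb C^n}\times\mathbb C^n$, we have
$$\Delta=e^{-i\pi/4}\mathbb R^n\times e^{i\pi/4}\mathbb R^n,\qquad T_vK_{j,v}=e^{i\theta_j}\mathbb R^m .$$

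Let $j<j'$, and let $v,v'\in\Delta$ differ in each of these $m$ coordinates. The three affine Lagrangians
$$\Delta,\qquad v+e^{i\theta_j}\mathbb R^m,\qquad v'+e^{i\theta_{j'}}\mathbb R^m\tag{2}$$
are products of lines, and in each factor the three lines bound a nondegenerate triangle. The cyclic order of its sides depends only on the cyclic order of their slopes in $\mathbb{RP}^1$. That order is the same in every factor.

Choose the sequence $\theta_j$ increasing or decreasing so that this is the order counted by the product
$$CF(\Delta,K_{j,v})\otimes CF(K_{j,v},K_{j',v'})\to CF(\Delta,K_{j',v'}).$$
Then (2) bounds exactly one holomorphic triangle, the product of the Riemann maps. It is rigid and regular, because each factor is [Se, §13].

Choose a small ball $W$ about the origin of the product chart, and then a small $r>0$, so that the following holds. For any distinct colours $j_l$ and any $|v_l|\le4r$, the Lagrangians $\Delta$ and $K_{j_l,v_l}$ meet $\overline W$ in discs. Any two of these discs meet in exactly one point, which is transverse and lies in $\frac14W$.

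The discs are uniformly separated on $\overline W\setminus\frac12W$. So (M) gives $\varepsilon_x>0$ such that:

**(W)** *A stable polygon with boundary on these Lagrangians, which meets $\frac12W$ and has area less than $\varepsilon_x$, lies in $W$.*

### 5.2 Triangulations

Take the barycentric subdivision of the cubical grid in $\mathbb R^m\cong\Delta$. Colour each vertex by the dimension of the cell of which it is the centre. The vertices of a simplex then have distinct colours, and we always list them in increasing colour.

Apply a generic linear map, so that every edge has nonzero component in all $m$ coordinates. Then scale by $h>0$ and move each vertex by less than $h^2$. For small $h$ the result is still a triangulation.

Let $\mathcal T$ be the finite subcomplex formed by the $m$-simplices that meet $B(3r)$. For small $h$ it lies in $B(4r)$. For a vertex $v$ of colour $j$, write $A_v,B_v,K_v$ for $A_{j,v},B_{j,v},K_{j,v}$. The intersection points in $W$ give generators
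$$p_v\in CF(\Delta,K_v),\qquad q_v\in CF(K_v,\Delta),\qquad x_{vv'}\in CF(K_v,K_{v'})\ \text{ for each edge }vv'.$$

**Lemma 3.** *After shrinking $r$, there is a constant $C$ such that the following holds for all small $h$. For every edge $vv'$, the moduli space of stable triangles in $W$ with inputs $p_v,x_{vv'}$ and output $p_{v'}$ is one regular point. Its area $\alpha_{vv'}$ is at most $Ch^2$.*

*Proof.* By Stokes' theorem, the area is determined by the three corners. They lie within $O(h)$ of each other, so the area is $O(h^2)$.

Suppose the first assertion fails for a sequence of edges with $v\to0$ and $h\to0$. There are finitely many model edges up to translation, so we may assume they all come from one. Rescale by $1/h$ about $v$. The almost complex structures and the Lagrangians converge, smoothly on compact sets, to the standard structure and to a model (2).

The rescaled areas are bounded. Outside a fixed ball, the three rescaled discs are uniformly separated. So monotonicity confines the rescaled triangles to a fixed compact set. There are no bubbles, by exactness. There are no nonconstant strips, because each pair of discs meets only once.

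By Gromov compactness, any sequence of these triangles therefore converges to the unique model triangle. That triangle is regular. The implicit function theorem gives exactly one nearby solution, and it is regular. This is a contradiction. ∎

Put $U_x=B(r)$. Choose a finite subcover $U_1,\dots,U_\nu$ of $X$, and from now on use only these $\nu$ charts. The Lagrangians $K_{j,v}$ with $|v|\le4r$, from all these charts, form a compact family $\mathfrak K$. This family does not depend on $h$.

### 5.3 A uniform estimate

Tori from different charts may be almost tangent, so polygons of small area can be long and thin. The next lemma shows that their sides on $\Delta$ are nevertheless short.

**Lemma 4.** *For every $k_0$ and $\rho>0$ there is $\varepsilon>0$ with the following property. Consider a stable polygon with at most $k_0+1$ marked points, with boundary on $\Delta$ and on members of $\mathfrak K$, and with area less than $\varepsilon$. Then each of its sides on $\Delta$ has diameter less than $\rho$.*

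*Proof.* Let $F$ be the union of the sets $K\cap\Delta$, over the members $K\in\mathfrak K$ that occur on the boundary. It has at most $f=2^n(k_0+1)$ points.

A connected set of diameter at least $\rho$ cannot be covered by $f$ balls of radius $\rho/4f$. So a side on $\Delta$ of diameter at least $\rho$ contains a point $y$ at distance at least $\rho/4f$ from $F$.

The set $K\cap\Delta$ varies continuously with $K\in\mathfrak K$. By compactness, $y$ is therefore at distance at least $\rho'$ from every $K$ that occurs. Here $\rho'>0$ depends only on $\mathfrak K$, $k_0$ and $\rho$, and we may assume $\rho'<\min(\rho/4,r_0)$.

The polygon leaves $B(y,\rho')$, and its boundary in that ball lies on $\Delta$. By (M), its area is at least $c\rho'^2$. ∎

### 5.4 Choice of constants

We make the remaining choices in the following order.

1. Put $k_0=\nu(m+2)$. Choose $\rho>0$ such that $4\nu\rho$ is less than a Lebesgue number of the cover $\{U_i\}$, and $\rho<r/10$ in each chart.
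2. Choose $\varepsilon$ as in Lemma 4, and smaller than $a$ and $\varepsilon_x$ in each chart. Take it also smaller than the area of any nonconstant sphere and than the valuation of $b_\Delta$. By (F1), the condition $b_\Delta\equiv0\bmod T^\varepsilon$ persists when perturbations are changed.
3. Choose $h$ so small that §5.2 applies in each chart, that all simplices have diameter less than $\rho$, and that
$$\gamma:=mCh^2\quad\text{satisfies}\quad\nu\gamma<\min(\varepsilon,\delta).$$
4. Move the vertices one at a time, within the allowed distance $h^2$, so that all the tori $A_v,B_v$ from all charts are pairwise transverse and have no triple points. Sard's theorem allows this, since translations act transitively. It also allows transversality to any given collection.

Let $\mathbb A$ be the collection of all the $A_v$ and $B_v$, with the spin structures of Lemma 2. Give $K_v$ the product spin structure and the orientation for which $p_v$ is even.

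The Lagrangians $\Delta$ and $K_v$ are pairwise transverse. Construct their category as in (F2), for the given $k_0$ and for $E_0=\varepsilon$. By Lemma 4 we can ensure:

**(S)** *On the support of $\mathfrak m_{k,E}$, for $k\le k_0$ and $E<\varepsilon$, consecutive marked points joined by a side on $\Delta$ are at distance less than $\rho$.*

## 6. Generating the diagonal

Equip $\Delta$ with $b_\Delta$, and each $K_v$ with any bounding cochain divisible by $T^\varepsilon$. Suitable ones are constructed in §7. Let $\mathcal B$ be the resulting uncurved category, and let $\mathcal K$ be the full subcategory on the $K_v$. Put $Q=(\mathcal B/\mathcal K)(\Delta,\Delta)$.

**Proposition 5.** $T^{\nu\gamma}[1]\in T^\varepsilon H^*Q$.

In this section $\equiv$ means congruence modulo $T^\varepsilon$. The bounding cochains do not contribute to such congruences.

### 6.1 Simplicial chains inside the bar complex

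Fix one chart. For a simplex $s=(v_0,\dots,v_k)$ of $\mathcal T$, put
$$\langle s\rangle=p_{v_0}|x_{v_0v_1}|\cdots|x_{v_{k-1}v_k}|q_{v_k}\in Q,\qquad \alpha(s)=\sum_{l=1}^k\alpha_{v_{l-1}v_l}\le\gamma .$$
By (W), every polygon contributing to $D\langle s\rangle$ modulo $T^\varepsilon$ lies in $W$. There the Lagrangians are discs in a ball, so they are exact and can be graded. Thus the corners of such a polygon determine its area and its index.

*Areas.* Normalize the primitive on $K_v\cap W$ to agree at $v$ with the primitive on $\Delta\cap W$. The area of a polygon is the sum of the actions of its inputs minus the action of its output. The generators $p_v,q_v$, and forms on $\Delta$, have action $0$. By Lemma 3, $x_{vv'}$ has action $\alpha_{vv'}$.

*Degrees.* Grade $K_v\cap W$ so that $p_v$ has degree $0$. Then $q_v$ has degree $m$. Since the triangle of Lemma 3 is rigid, $x_{vv'}$ has degree $0$.

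Consider $\mathfrak m_l$ applied to a proper subword of $\langle s\rangle$. There is only one possible output in $W$, and its degree is the sum of the input degrees. As $\mathfrak m_l$ has degree $2-l$, the result is $\equiv0$ unless $l=2$.

On the whole word we have
$$\mathfrak m_{k+2}\langle s\rangle\equiv T^{\alpha(s)}\psi(s),\qquad\psi(s)\in\Omega^{m-k}(\Delta).$$
By (S), the form $\psi(s)$ has compact support in $O(s)$, the open Euclidean $2\rho$-neighbourhood of $s$.

For a vertex $v$, the moduli space defining $\psi(v)$ is a single constant regular polygon. So $\int\psi(v)=\pm1$. Using this and Lemma 3, change the signs of the generators $q_v$ and $x_{vv'}$ so that
$$\int\psi(v)=1,\qquad \mathfrak m_2(p_v,x_{vv'})\equiv T^{\alpha_{vv'}}p_{v'}.\tag{3}$$

The other products are now forced. The $A_\infty$ relation for $(p_v,x_{vv'},x_{v'v''})$ reads
$$\mathfrak m_2\big(p_v,\mathfrak m_2(x_{vv'},x_{v'v''})\big)\equiv T^{\alpha_{vv'}+\alpha_{v'v''}}p_{v''}.$$
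The exponent on the right is less than $\varepsilon$. Hence
$$\mathfrak m_2(x_{vv'},x_{v'v''})\equiv T^{\alpha_{vv'}+\alpha_{v'v''}-\alpha_{vv''}}x_{vv''}.\tag{4}$$

Next write $\mathfrak m_2(x_{vv'},q_{v'})\equiv\lambda T^{\alpha_{vv'}}q_v$ with $\lambda\in\mathbb R$. The relation for $(p_v,x_{vv'},q_{v'})$ gives $\psi(v')-\lambda\psi(v)=\pm d\psi(vv')$. Integrating shows $\lambda=1$, so
$$\mathfrak m_2(x_{vv'},q_{v'})\equiv T^{\alpha_{vv'}}q_v.\tag{5}$$

Put $w(s)=T^{\gamma-\alpha(s)}\langle s\rangle$, and extend $w$ and $\psi$ linearly to simplicial chains. All letters are even, so the term of $D$ that removes $v_l$ has sign $(-1)^l$. Equations (3)–(5) give
$$Dw(s)\equiv w(\partial s)+T^\gamma\psi(s).\tag{6}$$
Apply $D$ again. On $\Omega(\Delta)$ we have $\mathfrak m_1\equiv\pm d$, and $\gamma<\varepsilon$. Therefore
$$d\psi(s)=\pm\psi(\partial s),\tag{7}$$
with a sign that depends only on $\dim s$.

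Let $c$ be the sum of the $m$-simplices of $\mathcal T$, coherently oriented. Its boundary lies outside $B(3r)$.

**Lemma 6.** *For one of the two orientations of $c$, the function $\psi(c)$ equals $1$ on $B(2r)$.*

*Proof.* Regard $\psi(s)$ as a compactly supported current of dimension $\dim s$. By (7), after changing signs in positive dimensions, $\psi$ is a chain map from simplicial chains to currents. Integration over simplices is a second such chain map $I$.

Both maps send a vertex to a current with total integral $1$. Both send $s$ to a current supported in the convex set $O(s)$, and $O(s')\subset O(s)$ for each face $s'$ of $s$. The compactly supported currents on a convex open set have homology $\mathbb R$, concentrated in dimension $0$.

The acyclic carrier theorem therefore gives a chain homotopy $G$ from $I$ to $\psi$, with $G(s)$ supported in $O(s)$. There are no currents of dimension $m+1$, so
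$$\pm\psi(c)-I(c)=G(\partial c).$$
The right side vanishes on $B(2r)$, while $I(c)$ is the constant function $\pm1$ there. ∎

### 6.2 Multiplying the errors

A *basic word* in $Q$ is either a form on $\Delta$, or a word of length at least two whose letters are intersection points or forms. In the second case, its first and last letters are points of $\Delta$. We say a basic word is *anchored in* a nonempty set $\Sigma\subset\Delta$ if the support of the form, respectively both of these points, lie in $\Sigma$. Nothing is required of the interior letters.

Let $c_i$ be the chain of Lemma 6 in the $i$-th chart, and put
$$e_i=T^\gamma\cdot1-Dw(c_i)\in Q .$$
This is a cycle cohomologous to $T^\gamma\cdot1$. By (6),
$$e_i\equiv T^\gamma\big(1-\psi(c_i)\big)-w(\partial c_i).$$
Cut the function $1-\psi(c_i)$ into pieces using a fine partition of unity. Lemma 6 then gives:

**(E)** *Modulo $T^\varepsilon$, the cycle $e_i$ is a linear combination of basic words of length at most $m+1$. Each is anchored in a set that has diameter at most $\rho$ and is disjoint from $U_i$.*

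**Lemma 7.** *Let $w,w'$ be basic words of total length at most $k_0$, anchored in $\Sigma,\Sigma'$. Modulo $T^\varepsilon$, their product vanishes if $\mathrm{dist}(\Sigma,\Sigma')\ge\rho$. Otherwise it is a linear combination of basic words anchored in the $\rho$-neighbourhood of $\Sigma\cup\Sigma'$.*

*Proof.* Each term of the product applies one operation to a final segment of $w$ followed by an initial segment of $w'$. In the polygons defining that operation, the last letter of $w$ and the first letter of $w'$ are joined by a side on $\Delta$. The first assertion follows from (S).

If the operation does not absorb the first letter of $w$, that letter is unchanged. If it does, the output is joined to that letter by a side on $\Delta$, and so lies within $\rho$ of $\Sigma$. The same argument applies to the last letter of $w'$. ∎

*Proof of Proposition 5.* Form the product $e=(\cdots(e_1e_2)\cdots)e_\nu$. It is a cycle cohomologous to $T^{\nu\gamma}\cdot1$.

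Expand it modulo $T^\varepsilon$ using (E). Consider a product of basic words anchored in sets $\Sigma_1,\dots,\Sigma_\nu$. Their total length is at most $k_0$. By Lemma 7 and induction, the product of the first $i$ words is either $\equiv0$, or a combination of words anchored in one set that contains $\Sigma_1\cup\dots\cup\Sigma_i$ and has diameter at most $4i\rho$.

If the full product were nonzero, then $\Sigma_1\cup\dots\cup\Sigma_\nu$ would have diameter less than the Lebesgue number. It would therefore lie in some $U_i$. This is impossible, since $\Sigma_i$ is nonempty and disjoint from $U_i$.

Hence $e=T^\varepsilon e'$ for some $e'\in Q$. Since $Q$ is torsion-free, $e'$ is a cycle. ∎

## 7. Proof of the theorem

Let $\mathbb L\supset\mathbb A$ and $\mathcal F=\mathrm{Fuk}(X,\mathbb L)$. Let $\mathcal A$ consist of the tori of $\mathbb A$ with the bounding cochains of Lemma 2.

### Product Lagrangians

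Let $K=A\times B$ be one of the $K_v$. After inserting $b_A$ and $b_B$, the space $\mathcal N_K(A,B)$ is a module over the curved algebra of $K$. By (F3), its element $u=1$ satisfies the hypothesis of (A4).

A quilt with these boundary conditions splits into stable discs on $A$ and on $B$. So $\mathfrak n_0(u)\equiv0\bmod T^a$, by Lemma 2. Thus (A4) gives a bounding cochain $b_K\equiv0\bmod T^a$ for which $u$ is closed. Use these bounding cochains to define $\mathcal B$.

Now $Z\mapsto\mathcal N_Z$ is a contravariant $A_\infty$-functor from $\mathcal B$ to $\mathcal F$-bimodules. By (F3), (A1) and (A2), the cycle $u$ induces a homotopy equivalence
$$\mathcal F(-,A)\,\widehat\otimes\,\mathcal F(B,-)\;\simeq\;\mathcal N_K,\tag{8}$$
possibly with a shift of parity, which plays no role below.

### The diagonal

Let $L$ be an object of $\mathcal F$. By (A4), there is a unique object $\sigma L$ on the same Lagrangian for which $u\in\mathcal N_\Delta(L,\sigma L)$ is closed. Applying (A4) on the other side shows that $\sigma$ is a bijection on objects. By (F3), (A1) and (A2), the cycle $u$ induces homotopy equivalences
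$$\mathcal F(\sigma L,-)\simeq\mathcal N_\Delta(L,-),\qquad\mathcal F(-,L)\simeq\mathcal N_\Delta(-,\sigma L).\tag{9}$$

Consider the functor $P:L\mapsto\mathcal N_\Delta(L,-)$, and the composite
$$\mathcal F(L_0,L_1)\longrightarrow\mathrm{Hom}_{\mathcal F}(PL_1,PL_0)\xrightarrow{\ \mathrm{ev}_u\ }\mathcal N_\Delta(L_0,\sigma L_1).$$
The second arrow is an equivalence by (A3), and the composite is an equivalence by (9). So $P$ induces equivalences on all morphism complexes.

Composition with $P$ maps the natural transformations of $\mathrm{id}_{\mathcal F}$ to those of $P$, and is multiplicative on cohomology [Se, §1]. It is a quasi-isomorphism, by the complete length filtration. Its source is the Hochschild complex, and its target is the complex of bimodule endomorphisms of $\mathcal N_\Delta$. We obtain a ring isomorphism
$$HH^*(\mathcal F)\cong H^*\mathrm{Hom}_{\mathcal F\text{-}\mathcal F}(\mathcal N_\Delta,\mathcal N_\Delta).\tag{10}$$
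Hochschild and quantum cohomology are graded commutative, so we need not distinguish rings from their opposites.

### Proof of (A)

The functor $\mathcal N$ gives a morphism of right $\mathcal B$-modules
$$\phi_Z:\mathcal B(\Delta,Z)\longrightarrow\mathrm{Hom}_{\mathcal F\text{-}\mathcal F}(\mathcal N_Z,\mathcal N_\Delta).$$
Let $M$ be its cone, which is complete.

Take $Z=K=A\times B$ in $\mathcal K$. By (8), (9) and (A3), evaluation at $u$ is an equivalence
$$\mathrm{Hom}_{\mathcal F\text{-}\mathcal F}(\mathcal N_K,\mathcal N_\Delta)\to\mathcal N_\Delta(A,B).$$
Its composite with $\phi_K$ is the map $\mathcal B(\Delta,K)\to\mathcal N_\Delta(A,B)$ given by acting on $u$. This is an equivalence by (F3) and (A1). So $\phi_K$ is an equivalence, and $M$ is contractible on $\mathcal K$.

By (F3), (A1) and (A2), the unit of $\Delta$ acts on $\mathcal N_\Delta$ by a homotopy equivalence. By the five lemma, it acts bijectively on $H^*M(\Delta)$.

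Since $\nu\gamma<\varepsilon$, Proposition 5 and Lemma 1 give $T^{\nu\gamma}H^*M(\Delta)=0$. Hence the kernel and cokernel of $H^*\phi_\Delta$ are killed by $T^\delta$. Through (F4) and (10), the map $H^*\phi_\Delta$ becomes a ring homomorphism
$$\kappa:QH^*(X;\Lambda_0)\to HH^*(\mathcal F).$$
It is injective because its source is torsion-free. This proves (A). ∎

### Proof of (B) and (C)

Both follow from one statement.

**Claim.** *If a complete, strictly unital right $\mathcal F$-module $M$ is contractible on $\mathcal A$, then $T^\delta H^*M(L)=0$ for every object $L$.*

To prove it, put $L_0=\sigma^{-1}L$ and define a complete right $\mathcal B$-module by
$$M'(Z)=\mathrm{Hom}_{\mathcal F}\big(\mathcal N_Z(L_0,-),M\big).$$
By (8), (9) and (A3),
$$M'(\Delta)\simeq M(L),\qquad M'(A\times B)\simeq\mathrm{Hom}_{\Lambda_0}\big(\mathcal F(L_0,A),M(B)\big).$$
The last complex is contractible, because $M(B)$ is. The unit of $\Delta$ acts bijectively on $H^*M'(\Delta)$, as before. Proposition 5 and Lemma 1 prove the claim.

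For (B), apply the claim to the module
$$L'\longmapsto\mathrm{Cone}\Big(\mathcal F(L,L')\to\mathrm{Hom}_{\mathcal A}\big(\mathcal F(L',-),\mathcal F(L,-)\big)\Big).$$
It is complete and strictly unital. It is contractible for $L'\in\mathcal A$, by (A3).

For (C), apply the claim to the $T$-adic completion of the module $\mathcal F(L,-)_{\mathcal A}$. Its contraction on $\mathcal A$ extends to the completion. We find that $T^\delta\cdot1_L$ is a boundary in the completion of $(\mathcal F/\mathcal A)(L,L)$. Approximating a primitive modulo $T^E$ gives
$$T^\delta\cdot1_L=Dy_E+T^Ez_E$$
in the uncompleted complex. The element $z_E$ is a cycle, because the complex is torsion-free. Since $E$ is arbitrary, this is the first assertion of (C).

Finally, suppose $\mathcal G$ split-generates $L$ over $\Lambda$. Then $[1_L]$ vanishes in the ring $H^*(\mathcal F/(\mathcal A\cup\mathcal G))(L,L)$ after inverting $T$. So some power $T^E$ kills that whole ring. The last displayed identity, for this $E$, gives $T^\delta[1_L]=0$ there. ∎
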